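\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{Twin primes in CM-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11R44; Secondary 11R27, 11N36, 11P32}

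\begin{document}

\begin{abstract}
The sieve of Maynard and Tao produces pairs of prime elements at bounded
distance in every number field, but it does not tell us which distance
occurs. We show that the distance can be prescribed in every CM-field
whose degree exceeds an absolute constant. In particular, these fields
have infinitely many twin primes. The proof looks for primes whose
difference is a unit multiple of the given one. The units of a CM-field
are essentially real, so this requires an estimate for exponential sums
over primes along the translates of the real subfield.
\end{abstract}

\maketitle

\section{Notation}

Throughout, $K$ is a CM-field with maximal real subfield $F$.
\begin{itemize}
\item $d=(F:\Q)$, $n=2d$ and $r=d-1$; a bar denotes complex conjugation;
\item $v$ runs through the $d$ infinite places, and
  $|\alpha|=\max_v|\alpha|_v$; the components of $\theta\in F\otimes\R$
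  are $\theta_v$;
\item $\Nm$ is the absolute norm and $\Res$ the residue of $\zeta_K$ at $1$;
\item $\fd_K$ is the different, $T_K=(K\otimes\R)/\fd_K^{-1}$ has measure
  $1$, $\|\xi\|$ is the distance from $\xi$ to $\fd_K^{-1}$, and
  $e(\xi)=\exp(2\pi i\Tr_{K/\Q}\xi)$; likewise for $F$;
\item the denominator of $\rho\in K$ is the largest integral ideal $\fq$
  with $\fq\rho\subseteq\fd_K^{-1}$;
\item $E$ is the group of totally positive units of $F$, with basis
  $\eps_1,\dots,\eps_r$;
\item $h\in\OO_K$ is nonzero and lies in every prime ideal of norm $2$,
  and $\pr(\xi)=\Tr_{K/F}(h\xi)$ maps $T_K$ to $T_F$.
\end{itemize}
We fix $w$, large in terms of $K$ and $h$, and let $W$ be the product of
the rational primes up to $w$. Then we let a multiple $P$ of $W$ tend to
infinity. Constants $c,C$ and implied constants depend on $K$ and $h$,
unless they are called absolute or carry the subscript $w$.
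\begin{itemize}
\item $L=\log P$ and $X=P^n$;
\item $G=\OO_K/P\OO_K$ is represented by the integers in $P\mathcal D$,
  where $\mathcal D$ is a fixed fundamental parallelotope for $\OO_K$
  not containing $0$;
\item $\EE$ denotes a mean value; norms and inner products on $G$ are
  normalized, and $\hat f(\xi)=\EE f(\alpha)e(-\xi\alpha)$ for
  $\xi\in\hat G=P^{-1}\fd_K^{-1}/\fd_K^{-1}$;
\item $\Phi$ is smooth and compactly supported in the part of the
  interior of $\mathcal D$ where $\Nm\ne0$, with $0\le\Phi\le1$ and
  with mean square at least $1/2$ on $\mathcal D$;
\item $\Lambda(\alpha)=\Res\cdot\Phi(\alpha/P)\log\Nm\alpha$ if $\alpha$
  is prime (that is, generates a prime ideal), and $\Lambda(\alpha)=0$
  otherwise;
\item $\fM_K(Q)$ is the set of $\xi\in T_K$ with $\|q\xi\|\le Q/P$ for
  some nonzero $q\in\OO_K$, $|q|\le Q$; likewise $\fM_F(Q)$.
\end{itemize}

Four known results will be used. The first is Mertens' formula
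$\prod_{\Nm\fp\le z}(1-1/\Nm\fp)^{-1}\sim e^\gamma\Res\log z$; see
\cite{R}. The second is the upper bound sieve \cite{HRi}: for distinct
$h_1,\dots,h_4\in\OO_K$,
\begin{equation}\label{sieve}
\EE\prod_i\Lambda(\alpha+h_i)\ll
\prod_{\fp\mid\prod_{i<j}(h_i-h_j)}(1-1/\Nm\fp)^{-3}
\end{equation}
whenever $|h_i|=o(P)$.

The third is Mitsui's prime number theorem in Kai's form
\cite[Theorem 3.1.1]{K}. If $\Nm\fq\le\exp(c\sqrt L)$, the sum of
$\Res\cdot\log\Nm\pi$ over the primes $\pi$ in a convex subset of
$P\mathcal D$ and an invertible class mod $\fq$ equals the number of
integers in that subset divided by $\varphi(\fq)$. The error is
$O(X\exp(-c\sqrt L))$, plus $O(X^{\beta_1})$ if there is an exceptional
zero $\beta_1$ mod $\fq$.

Call $P$ \emph{good} if no real Hecke character with conductor of norm
at most $\exp(L^{0.36})$ has a real zero beyond $1-L^{-0.55}$. There are
infinitely many good $P$. Otherwise the uniqueness of the exceptional
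zero, applied to the product of two conductors, would force all large
multiples of $W$ to share one zero, which is absurd. We only consider
good $P$. Cutting $P\mathcal D$ into boxes of side $P\exp(-L^{0.4})$
then gives
\begin{equation}\label{pnt}
\hat\Lambda(\rho+\beta)=\frac{\mu(\fq)}{\varphi(\fq)}\hat\Phi(P\beta)
+O(\exp(-L^{0.38}))
\end{equation}
if $\rho$ has denominator $\fq$ and $\Nm\fq,\,P|\beta|\le\exp(nL^{0.35})$.
Here $\hat\Phi$ is normalized by the volume of $\mathcal D$.

The fourth is Freedman's inequality for matrices \cite[Corollary 1.3]{T}.
Let $M=\sum M_j$ be a sum of martingale differences of size $D\times D$.
Suppose that $\|M_j\|\le R$, and that the sums of the conditional
expectations of $M_jM_j^*$ and of $M_j^*M_j$ have norm at most $V$. Then
$\|M\|\ge y$ has probability at most $2D\exp(-y^2/(2V+2Ry/3))$.

\section{Polignac's conjecture}

The Hardy--Littlewood conjecture for number fields, formulated by Gross
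and Smith \cite{GS}, predicts infinitely many prime pairs $\pi$, $\pi+h$.
(Our condition on $h$ is the obvious one: a prime ideal of norm $2$ that
does not contain $h$ contains $\pi$ or $\pi+h$.) Castillo, Hall, Lemke
Oliver, Pollack and Thompson \cite{C} extended Maynard's theorem \cite{M}
to number fields. They obtained infinitely many pairs for some
unspecified $h$ in a finite set. In $\mathbb F_q[t]$ prescribed
differences were found by Hall \cite{Ha}, and Sawin and Shusterman
\cite{SS} proved the asymptotic formula for suitable $q$. We know of no
published result that settles a given $h$ in a CM-field.

\begin{thm}\label{T}
There is an absolute constant $d_0$ with the following property. If $K$
is a CM-field of degree at least $2d_0$, and if $h\in\OO_K$ is nonzero
and lies in every prime ideal of norm $2$, then there are infinitely
many pairwise non-associate primes $\pi\in\OO_K$ for which $\pi+h$ is
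prime.
\end{thm}

\begin{cor}
Every CM-field of degree at least $2d_0$ has infinitely many twin primes
$\pi$, $\pi+2$, and every nonzero element of $2\OO_K$ is a sum of two
primes in infinitely many ways. In particular this holds in $\Z[\zeta_m]$
for all but finitely many $m$.
\end{cor}

It suffices to find primes that differ by $hu$ with $u\in E$, since we
may divide by $u$. Rescaling a gap by a unit is also the idea, credited
to Entin, behind \cite[Theorem 1.4(i)]{C} for $\mathbb F_q[t]$. By
Hasse's theorem on the unit index \cite[Satz 14]{H}, the roots of unity
and the units of $F$ generate a subgroup of index at most $2$ in
$\OO_K^\times$. So all available shifts lie in finitely many real
subspaces of half the dimension, and we use those in $h\OO_F$. As a
result, the exceptional frequencies form whole fibres of $\pr$, which
are too large for pointwise estimates of Vinogradov's type.

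Section 3 shows that there are few exceptional fibres. This is in the
spirit of Host's proof of Rudolph's theorem \cite{Ho} and of its
effective form \cite{B}. Section 4 bounds the Fourier mass of the primes
on one fibre; its model is the work of Fouvry and Iwaniec \cite{FI} on
Gaussian primes with one coordinate restricted. Section 5 shows that the
remaining frequencies are harmless although the primes have density
zero. Section 6 completes the proof.

\medskip\noindent{\bf Remark.} The constant $d_0$ is very large, and we
have not computed it. We obtain no asymptotic formula for the number of
pairs.

\section{Exponential sums over units}

Let $\nu$ be the indicator function of the integers coprime to all $\fp$
with $\Nm\fp\le w$, normalized to have mean $1$, and put
$\fS=\EE\,\nu(\alpha)\nu(\alpha+h)$. Then $\fS\gg1$ by the condition on
$h$, and $\max\nu\asymp\log w$. For a probability measure $\sigma$ on
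$E$ put
\begin{gather*}
A_\sigma f(\alpha)=\tfrac12\int(f(\alpha+hu)+f(\alpha-hu))\,d\sigma(u),\\
\hat\sigma(\theta)=\int e(u\theta)\,d\sigma(u),\qquad
\sigma^\sharp(\theta)=\max_{t\in W^{-1}\fd_F^{-1}}|\hat\sigma(\theta+t)|.
\end{gather*}
Thus $A_\sigma$ has Fourier multiplier $\operatorname{Re}\hat\sigma(\pr\xi)$.
Finite sets are identified with their uniform measures. Put
$D=\fS+A_\sigma\nu$, where $\sigma$ is uniform on the classes of $E$
mod $W$, and
$$a=(\nu/D)^{1/2},\qquad S_\sigma=aA_\sigma a .$$
Then $\|a\|_\infty^2\ll\log w$, $\EE\,\nu D=2\fS$, and $a(u\alpha)=a(\alpha)$
for $u\in E$.

For $\theta\in T_F$ let $S_\sigma(\theta)$ be the operator on functions
on $\OO_K/W$ obtained from $S_\sigma$ by giving the shifts $\pm hu$ the
factors $e(\pm u\theta)$. The functions on $G$ split into orthogonal
spaces $e(\xi\alpha)\cdot\{\text{functions mod }W\}$, and $S_\sigma$
acts on such a space as $S_\sigma(\pr\xi)$. Clearly
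\begin{equation}\label{conv}
\|S_{u\sigma}(\theta)\|=\|S_\sigma(u\theta)\|,\qquad
\|S_{\sigma*\sigma'}(\theta)\|\le
\|a\|_\infty^2\int\sigma'^\sharp(u\theta)\,d\sigma(u).
\end{equation}
If $\sigma$ gives each class mod $W$ at most $1+\eps$ times its uniform
weight, Schur's test with the vector $(\nu D)^{1/2}$ gives
\begin{equation}\label{schur}
\|S_\sigma(\theta)\|\le1+\eps .
\end{equation}
For any place $v_0$ the vectors $(\log u_v)_{v\ne v_0}$, $u\in E$, form
a lattice in $\R^r$. So \eqref{schur} holds with small $\eps$ for the
units in a convex body of large inradius.

We now choose our measure. A small absolute constant $\lambda_0$, a power
of $2$, will be fixed in Section 6. Put $\eta=10^{-6}$, and choose an
absolute constant $m$ with
$$\sqrt m\log(9/\lambda_0)\le\eta m,\qquad e^{-2\eta^2m}\le\lambda_0/1000 .$$
Assume $d\ge d_0=\max(10^7,10(m+1)^2/\lambda_0)$. Put $L'=L-L^{1/3}$ and
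$s_v=L'-\log u_v$, and define $Y$ by $(\frac12+\eta)mY=dL'$. For a tuple
$I=(v_0,\dots,v_m)$ of distinct places let $\cC_I$ be the set of $u\in E$
with
$$0\le s_{v_i}\le Y\quad(1\le i\le m),\qquad
0\le s_v\le L^{0.3}\quad(v\notin I).$$
Let $\mathcal R_I\subset\cC_I$ be the part where
$s_{v_1}+\dots+s_{v_m}\le dL'$.

For a power $\ell$ of $2$ let $\sigma_\ell$ be uniform on the units
$\prod\eps_i^{e_i}$ with $0\le e_i<\ell$. We put
$$\cU=(\EE_I\mathcal R_I)*\sigma_{\ell_*},\qquad A=A_\cU,\qquad S=S_\cU,$$
where $\ell_*\asymp L^{1/4}$. Then $\cU$ is an average of translates of
$\sigma_\ell$ for each $\ell\le\ell_*$, and it differs from
$\EE_I\mathcal R_I$ by $o(1)$ in total variation. Its units, and all the
translating units used below, satisfy
\begin{equation}\label{size}
|u|\le P\exp(-L^{1/3}/2).
\end{equation}

\begin{prop}\label{P1}
Let $\Theta$ be the set of $\theta\in P^{-1}\fd_F^{-1}/\fd_F^{-1}$ with
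$\|S(\theta)\|\ge\lambda_0$. Then $|\Theta|\le P^{5\eta d}$, and
$|\Theta\cap\fM_F(Q)|\le Q^{50\eta d}$ for
$\exp(L^{0.35})\le Q\le P^{1/20}$.
\end{prop}

We first prove three lemmas. The proposition rests on the third; the
other two are needed later.

\begin{lem}\label{L1}
For $\Nm\fq\ge2$, the probability under $\cU$ that $hu$ lies in a given
class mod $\fq$ is $\ll(\log\Nm\fq)^{-r}+L^{-r/4}$. Moreover
$\|A\Lambda\|_4\ll1$.
\end{lem}

\begin{proof}
If $\ell\le c\log\Nm\fq$, the elements $hu$ with $u$ in a translate of
$\sigma_\ell$ are distinct mod $\fq$, because their differences have norm
less than $\Nm\fq$. This gives the first claim.

Now expand $\|A\Lambda\|_4^4$. Terms with two equal shifts contribute
$O(L^{4-r/4})$. By \eqref{sieve} and H\"older's inequality, the others
contribute at most a constant times the mean of
$\prod_{\fp\mid h(u\pm u')}(1+18/\Nm\fp)$ over $u\ne u'$. This is
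$$\ll1+\sum_{2\le\Nm\fq\ll X}\frac{\mu^2(\fq)18^{\omega(\fq)}}{\Nm\fq}
\big((\log\Nm\fq)^{-r}+L^{-r/4}\big)\ll1 . \qedhere$$
\end{proof}

\begin{lem}\label{L2}
For $0<\kappa<1$, the set where $|\hat\sigma_\ell|\ge\kappa$ has measure
$\ll\exp(-c\ell\kappa^{8/r})$.
\end{lem}

\begin{proof}
Let $\ell_0$ be a power of $2$ near a large multiple of $\kappa^{-4/r}$,
and put $j=\lfloor\ell/\ell_0^2\rfloor$. We may assume $j\ge1$. The
integral of $|\hat\sigma_\ell|^{2j}$ is at most the largest probability
with which a sum $u_1+\dots+u_j$ of independent samples takes a given
value. Write $u_i=t_iq_i$, where $q_i$ has law $\sigma_{\ell_0}$ and
$t_i$ is the corner of the subcube containing $u_i$. Nonzero differences
$q-q'$ lie between $e^{-C\ell_0}$ and $e^{C\ell_0}$ at every place.

Fix $r$ places. Call $i$ \emph{crowded} at $v$ if $\log t_{i,v}$ is
within $3C\ell_0$ of $\log t_{i',v}$ for some $i'<i$. Suppose that at
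some $v$ at least $j/2$ indices are not crowded. Given the other
variables, the sum then determines the $q_i$ with these indices, one
after another in order of size. So a given value has conditional
probability at most $\ell_0^{-rj/2}$.

Otherwise there are at least $rj/2$ crowded pairs $(i,v)$. Given the
earlier $t_{i'}$, the index $i$ is crowded at $s$ prescribed places with
probability $\ll(C'j\ell_0/\ell)^s\le(C'/\ell_0)^s$. So this case has
probability at most $(C''/\ell_0)^{rj/2}$. Altogether the integral is at
most $\kappa^{2j}e^{-j}$, and the claim follows.
\end{proof}

\begin{lem}\label{L3}
Let $v_0,\dots,v_m$ be distinct places, where now $1\le m\le r$ is
arbitrary, and let $0<\lambda\le1$. Let $\cC$ consist of the $u\in E$ for
which $(\log u_v)_{v\ne v_0}$ lies in a box with sides $\ell$ in the
directions $v_1,\dots,v_m$. If all sides of the box are large in terms of
$K,h,w,\lambda$, the set where $\|S_\cC(\theta)\|\ge\lambda$ has measure
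at most $e^{-V\ell}$, where
$$V=\max\big(m/2-\sqrt m\log(3/\lambda),\ m\lambda^{1/m}/6\big).$$
\end{lem}

\begin{proof}
For $b>0$ define $\gamma_b$ by $e^{-\gamma_b/b}=\int_0^1e^{-y/b}dy$. Then
$\gamma_b\ge\max(0,\frac12-\frac1{24b},b\log\frac1b)$. We prove the bound
for every $V<m\gamma_b+b\log(\lambda/2)$. The choices $b=\sqrt m$ and
$b=(\lambda/2)^{1/m}/e$ then give the lemma.

Fix a small $\eps>0$ and then a much smaller $\eta_1>0$. Choose
$\omega_m,N_m,\dots,\omega_1,N_1$ in this order, each large in terms of
all earlier choices. Together with $N_i$ choose a set
$\cV_i=\{q_1,\dots,q_{N_i}\}\subset E$ such that
$|(q_j)_{v_i}-1-j/N_i|\le1/(4N_i)$. This is possible because $E$ is dense
in $\R_{>0}$ at each place. Cut the box in direction $v_i$ into slabs of
equal width between $\omega_i$ and $2\omega_i$. A slab is \emph{above}
another one if $u_{v_i}$ is larger on it.

\emph{Choice of slabs.} Let $\|S_\cC(\theta)\|\ge\lambda$. We choose one
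slab in each of the directions $v_1,\dots,v_m$ in turn. Let $\cC_i$ be
the intersection of the first $i$ of them, and put
$f_i=\|S_{\cC_i}(\theta)\|$. Call a slab in direction $v_i$ \emph{heavy}
if the corresponding norm $f$ for its intersection with $\cC_{i-1}$ is at
least $\eta_1$. Let $y$ be the number of heavy slabs above it, divided by
the number of all slabs. Some heavy slab satisfies
$$y+b\log f\ge b\log f_{i-1}+\gamma_b-\eps .$$
Otherwise the triangle inequality gives
$f_{i-1}\le\eta_1+e^{-\eps/2b}f_{i-1}$, which is impossible because
$f_{i-1}\ge\lambda e^{-2m/b}$ by induction. We choose this slab and call
its value $y_i$. Since $f_m\le2$ by \eqref{schur},
$$y_1+\dots+y_m\ge m(\gamma_b-\eps)+b\log(\lambda/2).$$

Next select a maximal family of heavy slabs above the chosen one, with
gaps at least $(1+\eps)\log N_i$ between each other and to the chosen
slab. It has $n_i\ge(y_i-3\eps)\ell/\log N_i$ members. There are at most
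$e^{\eps\ell}$ possibilities for all the chosen and selected slabs.

The intersection of a selected slab with $\cC_{i-1}$ is almost invariant
under multiplication by $\cV_i$, by the choice of the widths. Hence
\eqref{conv} shows that a proportion at least
$\eta_2=\eta_1/(4\|a\|_\infty^2)$ of its units satisfy
\begin{equation}\label{event}
\cV_i^\sharp(u\theta)\ge\eta_2 .
\end{equation}

\emph{Independence.} Fix the slabs, and take one unit from each of these
intersections. Order the units by increasing $i$, and for equal $i$ from
the top down. We claim that the $\theta$ satisfying all the conditions
\eqref{event} have measure at most $\prod(C_1/N_i)^{n_i}$, where $C_1$
depends only on $K,W,\eta_2$.

Let $u$ be the first unit, of type $i$, and let $\theta_{v_i}$ move
through an interval of length $N_i/u_{v_i}$. Along it each
$\hat\cV_i(u\theta+t)$ is a trigonometric sum whose frequencies are
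$u_{v_i}/2N_i$ apart, so its mean square is $O(1/N_i)$. Thus
$\cV_i^\sharp(u\theta)\ge\eta_2/2$ on a proportion at most $C_1/N_i$ of
the interval. Meanwhile the sum belonging to a later unit $u'$ of type
$i'$ changes by
$$\ll N_i\,(u'_{v_i}/u_{v_i})\max_{q\in\cV_{i'}}q_{v_i}.$$
So we may drop the first condition, gain a factor $C_1/N_i$, and lower
the later thresholds by these amounts. We repeat this with each unit in
turn. For fixed $u'$ the amounts form $m$ geometric series, and the gaps
make their total less than $\eta_2/2$. The claim follows.

Averaging over the units shows that the $\theta$ leading to the given
slabs have measure at most $\prod(C_1/\eta_2N_i)^{n_i}$. Now sum over the
possibilities for the slabs and let $\eps$ be small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Let $\theta\in\Theta$. By \eqref{schur}, at least a proportion
$\lambda_0/3$ of the tuples $I$ satisfy
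$\|S_{\mathcal R_I}(\theta)\|\ge\lambda_0/2$. As $d\ge d_0$, two of these
tuples, $I$ and $I'$, have no place in common.

Let $\ell=Y/j\ge L^{0.34}$ with $j$ an integer, and cut $\cC_I$ into
$j^m$ boxes. By Hoeffding's inequality, the complement of $\mathcal R_I$
and the boxes with centre outside $\mathcal R_I$ each carry at most a
proportion $\lambda_0/500$ of $\cC_I$. So some box $\cC$ with centre in
$\mathcal R_I$ has $\|S_\cC(\theta)\|\ge0.48\lambda_0$.

Outside a proportion $\lambda_0/500$ of $\cC$, the sum
$s_{v_1}+\dots+s_{v_m}$ exceeds its central value by at most $\eta m\ell$.
The remaining units satisfy $u_v\le U_v$, where
\begin{gather*}
\prod_vU_v=\exp\big((\tfrac12+\eta)m\ell+dL^{0.3}\big),\qquad
U_v=e^{L'}\ \ (v\notin I),\\
U_v\le P\ \ (v\ne v_0),\qquad U_{v_0}\le Pe^{\eta m\ell}.
\end{gather*}
For $j=1$ we also have $U_{v_0}\le P$. By \eqref{schur} it follows that
$\|S_\cC\|\ge\lambda_0/3$ on $\theta+\fB$, where
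$\fB=\{\beta:|\beta_v|\le c_w/U_v\}$.

The box $\fB$ injects into $T_F$, since the elements of $2\fB$ have small
norm. Lemma \ref{L3} and a maximal packing therefore show that the
$\theta$ belonging to $\cC$ are covered by $\exp(2\eta m\ell+O(L^{0.3}))$
translates of $2\fB$. For $j=1$ each translate contains
$\exp(O(L^{1/3}))$ points of $P^{-1}\fd_F^{-1}$. This proves the first
claim.

For the second, choose $j$ with $5d\log Q\le m\ell\le10d\log Q$. Write
each $\theta\in\Theta\cap\fM_F(Q)$ as $\rho+\beta$ with
$q\rho\in\fd_F^{-1}$, $|q|\le Q$ and $|q\beta|\le Q/P$. Suppose that
$\theta-\theta'\equiv\gamma\in4\fB$. Then $qq'(\gamma-\beta+\beta')$ lies
in $\fd_F^{-1}$ and has norm $\ll Q^{2d}e^{-m\ell/2}$, so it vanishes.
Hence $\theta-\theta'\equiv\beta-\beta'\in4\fB$.

If the same holds for the box coming from $I'$, then
$|\beta-\beta'|\ll e^{-L'}$, because every place lies outside $I$ or
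outside $I'$. So two translates, one for each tuple, leave
$\exp(O(L^{1/3}))$ possibilities for $\theta$. There are $O(L^{2m})$ pairs
of boxes, and the total is
$\exp(4\eta m\ell+O(L^{1/3}))\le Q^{50\eta d}$.
\end{proof}

\section{Vinogradov's method on a fibre}

The exponent in the next result must be proportional to $d$, with an
absolute factor.

\begin{prop}\label{P2}
For $\exp(L^{0.35})\le Q\le P^{1/100}$ and every $\theta$,
$$\sum_{\xi\in\hat G\setminus\fM_K(Q),\ \pr\xi=\theta}|\hat\Lambda(\xi)|^2
\ll Q^{-d/500}.$$
\end{prop}

We need a number field version of a familiar lemma.

\begin{lem}\label{L4}
Let $R\ge1$, $Y\ge CR$ and $Y\tau\le c$. If $\|y\theta\|\le\tau$ for at
least $R^{-d}Y^d$ elements $y\in\OO_F$ with $|y|\le Y$, then there is a
nonzero $q\in\OO_F$ with $|q|\ll R$ and $\|q\theta\|\ll R\tau/Y$.
\end{lem}

\begin{proof}
Write $y\theta=x_y+\beta_y$ with $x_y\in\fd_F^{-1}$ and $|\beta_y|\le\tau$.
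Then $y'x_y-yx_{y'}$ has size $O(Y\tau)$, hence vanishes. So
$\beta_y=y\beta$ for a fixed $\beta$, and all the $y$ lie in the box
$|y_v|\le\min(Y,\tau/|\beta_v|)$. Cut each side into about $Y/2R$ pieces.
Two of the $y$ fall into the same small box, and $q$ is their difference.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Let $\Xi$ be the range of summation; it has $O(X^{1/2})$ elements. Prime
powers are negligible by Parseval's identity. Apply Heath-Brown's identity
\cite{HB} with $100$ factors to the von Mangoldt function on ideals, and
split the norms of all variables smoothly into dyadic ranges. This gives
$L^{O(1)}$ functions $f$, with coefficients bounded by $L$ times a power
of the divisor function. In each of them either a variable with smooth
weight has norm at least $X^{0.3}$ (type I), or a product of variables has
norm between $X^{0.01}$ and $X^{0.31}$ (type II).

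\emph{Type I.} Poisson summation in the smooth variable gives, for every
fixed $B$,
$$|\hat f(\xi)|\ll L^C\sum_HH^{-0.99}n_H(\xi),\qquad
n_H(\xi)=\sum_\rho(1+P|\xi-\rho|)^{-B}.$$
Here $H\ll X^{0.7}$ runs through powers of $2$, and $\rho$ through the
elements of $K$ whose denominator has norm in $[H,2H)$. These $\rho$ are
$\gg H^{-2/n}$ apart, so $n_H\ll1+H^2/X$. For $H\ge X^{0.3}$ we obtain
$$H^{-1.98}\sum_{\xi\in\Xi}n_H(\xi)^2\ll
H^{-1.98}X^{1/2}(1+H^2/X)^2\ll X^{-0.08}.$$

Let $H<X^{0.3}$ and fix a denominator $\fq$. The image of
$\fq^{-1}\fd_K^{-1}/\fd_K^{-1}$ under $\pr$ has the form
$\mathfrak n^{-1}\fd_F^{-1}/\fd_F^{-1}$, where $\fq\mid h\mathfrak n$. So
its order lies between $cH^{1/2}$ and $2H$. Its points are more than
$1/P$ apart, and each has $O(H^{1/2})$ preimages. Summing over $\fq$ gives
$\sum_{\xi\in\Xi}n_H(\xi)\ll H^{3/2}$. The contribution of $H$ is
therefore $\ll H^{-0.48}$, which suffices if $H\ge Q^{n/3}$.

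If $H<Q^{n/3}$, then $\fq$ contains a nonzero element of size
$\ll Q^{1/3}$. Hence $P|\xi-\rho|\gg Q^{2/3}$ for $\xi\in\Xi$, and these
$H$ are negligible when $B$ is large.

\emph{Type II.} Let $\mathfrak c$ run through integral representatives of
the ideal classes. Choosing balanced generators, we write $\alpha=st$ with
$$s\in\mathfrak c^{-1},\quad t\in\mathfrak c,\quad |s|_v\asymp M,\quad
|t|_v\asymp N,\quad MN=P,\quad P^{0.01}\le N\le P^{0.31}.$$
Put $R=Q^{1/50}$, and discard the $t$ for which the ideal $(t,\bar t)$ has
norm greater than $R^{d/2}$. The discarded function is supported on those
$\alpha$ for which $(\alpha,\bar\alpha)$ has norm $\gg R^{d/2}$. Up to
ramified primes this ideal comes from $F$, so these $\alpha$ have density
$\ll R^{-d/4}$. By Cauchy's inequality and Parseval's identity they
contribute $\ll L^CR^{-d/8}=L^CQ^{-d/400}$.

Fourier inversion on $(K\otimes\R)^\times$ separates the variables in
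$\Phi(st/P)$. So we may assume that
$\hat f(\xi)=X^{-1}\sum c_sc'_te(-st\xi)$. We dualize the sum over $\xi$,
apply Cauchy's inequality in $s$, and sum over $s$ with a majorant whose
Fourier transform has compact support. The result is
$$\sum_{\xi\in\Xi}|\hat f(\xi)|^2\ll L^CN^{-n}
\max_z\#\{(t,\xi):\xi\in\Xi,\ \|t\xi-z\|\ll1/M\}.$$
It remains to show that this number of pairs is $\ll R^{-d/2}N^n$.

We use the following observation twice:
\begin{equation}\label{obs}
t\rho\in\fd_K^{-1}\ \text{ and }\ \|\pr\rho\|\le cN^{-2}
\quad\Longrightarrow\quad h\rho\in(t,\bar t)^{-1}\fd_K^{-1}.
\end{equation}
Indeed $t\bar t\pr\rho\in\fd_F^{-1}$, which forces $\pr\rho\in\fd_F^{-1}$.
Then $\bar th\rho=\bar t\pr\rho-\overline{th\rho}$ lies in $\fd_K^{-1}$.

Two frequencies paired with the same $t$ differ by $\rho+O(1/P)$ with
$\rho$ as in \eqref{obs}. So each $t$ occurs in $O(R^{d/2})$ pairs.
Suppose now that at least $R^{-d}N^n$ values of $t$ occur; we derive a
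contradiction. Multiplying by $h\bar t$ and taking the trace, we find that
these $t$ satisfy
\begin{equation}\label{quad}
\|t\bar t\theta-\Tr_{K/F}(h\bar tz)\|\ll N/M .
\end{equation}
Some coset of $\OO_F$ contains $\gg R^{-d}N^d$ of them. Differencing twice
on this coset gives $\|2y_1y_2\theta\|\ll N/M$ for $\gg R^{-4d}N^{2d}$
pairs $y_1,y_2\in\OO_F$ of size $O(N)$.

We have $N^2/M\le P^{-0.07}$ and $R\le P^{0.0002}$, so Lemma \ref{L4} is
applicable here and below. Applied in $y_1$, it gives
$\|2qy_2\theta\|\ll R^4/M$ with $0<|q|\ll R^4$, for $\gg R^{-4d}N^d$
values of $y_2$. We fix the most frequent $q$ and apply it in $y_2$. This
yields $q_0\in\OO_F$ with
$$0<|q_0|\ll R^{12},\qquad\|q_0\theta\|\ll R^{12}/P .$$

Now \eqref{quad} gives $\|q_0\Tr_{K/F}(h\bar tz)\|\ll R^{12}N/M$. Fix
$\omega\in\OO_K\setminus\OO_F$, and apply Lemma \ref{L4} to differences
within a coset of $\OO_F$ and within a coset of $\omega\OO_F$. We find
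nonzero $q_1,q_2\in\OO_F$ of size $O(R)$ with
$$\|q_0q_1\Tr_{K/F}(hz)\|+\|q_0q_2\Tr_{K/F}(h\bar\omega z)\|\ll R^{13}/M .$$
Since $(\omega-\bar\omega)hz=\omega\Tr_{K/F}(hz)-\Tr_{K/F}(h\bar\omega z)$,
the element $q_3=(\omega-\bar\omega)hq_0q_1q_2$ satisfies
$|q_3|\ll R^{14}$ and $\|q_3z\|\ll R^{14}/M$.

Take one of our pairs $(t,\xi)$. Then $q_3\xi=\rho+O(R^{14}/P)$ with
$t\rho\in\fd_K^{-1}$. As $q_0q_3\bar q_3$ lies in $F$, we get
$\|\pr(q_0\bar q_3\rho)\|\ll R^{40}/P$. Thus \eqref{obs} applies to
$q_0\bar q_3\rho$. Choose a nonzero $q_4\in(t,\bar t)$ with
$|q_4|\ll R^{1/4}$. Then $q=hq_0q_3\bar q_3q_4$ has $|q|\ll R^{41}$ and
$\|q\xi\|\ll R^{41}/P$. So $\xi\in\fM_K(Q)$, a contradiction.
\end{proof}

Put $g(\alpha)=\Lambda(\alpha)-\nu(\alpha)\Phi(\alpha/P)$. Together the
two propositions give

\begin{prop}\label{P3}
$\displaystyle\sum_{\pr\xi\in\Theta}|\hat\cU(\pr\xi)|^2|\hat g(\xi)|^2
\ll(\log w)^{2-r}+o(1)$.
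\end{prop}

\begin{proof}
Let $Q_0=\exp(L^{0.35})$ and $Q_{i+1}=Q_i^2$. If $\xi\in\fM_K(Q_{i+1})$,
then $\pr\xi\in\fM_F(Q_i^5)$, as one sees with the multiplier $q\bar q$.
So for $Q_i\le P^{1/100}$ the set $\fM_K(Q_{i+1})\setminus\fM_K(Q_i)$
contributes $\ll Q_i^{250\eta d-d/500}$ to
$\sum_{\pr\xi\in\Theta}|\hat\Lambda(\xi)|^2$. The last such $Q_i$ exceeds
$P^{1/200}$, and the complement of $\fM_K(Q_i)$ contributes
$\ll P^{5\eta d-d/10^5}$. The total is $o(1)$. By Poisson summation the
transform of $\nu\Phi$ is also negligible outside $\fM_K(Q_0)$.

The set $\fM_K(Q_0)\cap\hat G$ has $Q_0^{O(1)}$ elements
$\xi=\rho+\beta$, and \eqref{pnt} applies to them. The main term cancels
against that of $\nu\Phi$ unless $\Nm\fq>w$. By \eqref{size} and the decay
of $\hat\Phi$, we may replace $\hat\cU(\pr\xi)$ by $\hat\cU(\pr\rho)$ at a
total cost $o(1)$. Orthogonality and Lemma \ref{L1} bound what remains by
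a constant times
$$\sum_{w<\Nm\fq\le Q_0^n}\frac{\Nm\fq}{\varphi(\fq)^2}
\big((\log\Nm\fq)^{-r}+L^{-r/4}\big)\ll(\log w)^{2-r}+o(1). \qedhere$$
\end{proof}

\section{Green's transference principle}

Put $\tilde g=g/a$ on the support of $\nu$ and $\tilde g=0$ elsewhere.
Then $\la g,Ag\ra=\la\tilde g,S\tilde g\ra$. The obstacle is that
$\|\tilde g\|_2^2$ is of order $L$. As in Green's work \cite{G}, we use a
sieve majorant to show that the relevant part of $\tilde g$ behaves like
a function of bounded norm. The majorant is controlled by high traces, a
device that Helfgott and Radziwi\l\l\ \cite{HR} applied to graphs defined
by divisibility.

Fix an even function $0\le\chi_0\le1$ that equals $1$ on
$[-\frac12,\frac12]$, vanishes outside $[-1,1]$, and satisfies
$|\chi_0^{(j)}|\le C^{j+1}j!^2$. Let $\lambda_1$ be the power of $2$
nearest to $L^{-1/1000}$.

\begin{prop}\label{P4}
There is an absolute constant $C_0$, independent of $\lambda_0$ and $m$,
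such that
$$\|1_{|S|\ge\lambda}\,\tilde g\|_2^2\le C_0\fS\lambda^{-1/5}$$
for all powers $\lambda$ of $2$ with $\lambda_1/2\le\lambda\le1$. Moreover
$\la\tilde g,S\chi_0(S/\lambda_1)\tilde g\ra=o(1)$.
\end{prop}

We begin with the majorant. A \emph{random integer} is a Haar distributed
element of the profinite completion of $\OO_K$. Let $\varpi_z$ be the
indicator function of the integers having no prime factor with
$w<\Nm\fp\le z$, normalized to have mean $1$ on random integers. Then
$\varpi_z\le2\log z/\log w$. Put $z_*=\exp(L^{1/100})$.

The larger primes are treated with the Brun--Hooley sieve \cite{FH}. For
an even $k\le L^{1/8}$ put $R_i=X^{1/(32k2^i)}$ and $s_i=2i+2$, where
$i\ge0$ and $R_i>z_*$. Let $\omega_i(\alpha)$ count the $\fp\mid\alpha$
with $\max(R_{i+1},z_*)<\Nm\fp\le R_i$, and put
$$\Upsilon=\prod_i\sum_{j\le s_i}(-1)^j\binom{\omega_i}j
=\prod_i\binom{\omega_i-1}{s_i}\ge0 .$$
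This is a combination of indicator functions of ideals of norm at most
$R_0^8$. On random integers the mean of the $i$th factor exceeds the
probability of $\omega_i=0$ by at most $1/(s_i+1)!$, and this probability
is at least $1/3$. So the mean $\bar\Upsilon$ is within an absolute factor
of $\prod_{z_*<\Nm\fp\le R_0}(1-1/\Nm\fp)$. Mertens' formula now gives
\begin{equation}\label{maj}
|g|/\nu\le C_1k\,\varpi_{z_*}\Upsilon/\bar\Upsilon+1,
\qquad C_1\text{ absolute}.
\end{equation}

Let $p$ be $1$ or $a^2$. We consider two kinds of function $\Psi$:
\begin{enumerate}
\item[(a)] $\Psi=p(\varpi_{z'}-\varpi_z)$ with
  $w\le z\le z'\le\min(z^2,z_*)$; here we put $H=(\log z)^3$;
\item[(b)] $\Psi=p\,\varpi_{z_*}(\Upsilon/\bar\Upsilon-1)$; here we put
  $z=z_*$ and $H=\exp((\log L)^4)$.
\end{enumerate}
In both cases $|\Psi|\le H$ on $G$, since $\omega_i\le L$ there.

Let $B$ be a box $\{b\in\OO_F:|b|\le Y_0\}$ with $Y_0\le cz^{1/n}$, so
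that $\Nm(h(b-b'))\le z$ for $b,b'\in B$. Let $T$ be a real function on
$B$ with
$$|\hat T|\le1,\qquad\sum T(b)^2\le\rho,\qquad 1/z\le\rho\le1,$$
where $\hat T(\theta)=\sum T(b)e(b\theta)$. For units $u$ satisfying
\eqref{size} put $T_uf(\alpha)=\sum_bT(b)f(\alpha+hub)$.

\begin{lem}\label{L5}
Let $k\le L^{1/8}$ be even; in case {\rm(b)} it is the parameter of
$\Upsilon$. Put
$$\eps=|B|^4(CkH^2\rho^{1/4})^k+\exp(-L^{1/6}).$$
Suppose that $f$ is an average of functions $T_u\psi_u$ with
$\|\psi_u\|_2\le N$, and that $f=f_1+f_2$ with $\|f_1\|_\infty\le Z$ and
$\|f_2\|_2\le\zeta$, where $N,Z\ge1$. Then
$$\EE\,\Psi|f|^2\ll N^2\rho^{1/4}+HN\zeta+HZ|B|N^2\eps^{1/4}.$$
\end{lem}

\begin{proof}
Fix units $u,u'$. For $x=(b,b')\in B^2$ put
$\alpha_x=\alpha+hub+hu'b'$. In $\ell^2((B+B)^2)$, with standard basis
$\mathbf e$, define
$$y_x=\sum_cT(c)\mathbf e_{(b+c,b')},\qquad
y'_x=\sum_cT(c)\mathbf e_{(b,b'+c)},\qquad
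M_\alpha=\sum_x\Psi(\alpha_x)\,y'_xy_x^* .$$
The sums $\sum y_xy_x^*$ and $\sum y'_x{y'_x}^*$ have norm at most $1$,
and the vectors have squared length at most $\rho$. In particular
$\|M_\alpha\|\le H$ on $G$. We claim that
\begin{equation}\label{claim}
\|M_\alpha\|\le\rho^{1/4}\quad\text{outside a proportion $O(\eps)$ of the
$\alpha\in G$}.
\end{equation}

\emph{Random integers.} Consider first case (a), and reveal the residues
of a random $\alpha$ one prime at a time. The function $\Psi$ has
conditional mean $0$ given the primes of norm at most $z$. It depends on
a larger prime $\fp$ only through whether $\fp\mid\alpha$. So its
martingale differences are $c_\fp(\alpha)(1_{\fp\mid\alpha}-1/\Nm\fp)$,
where $|c_\fp|\le2H$ and $c_\fp$ depends on the earlier primes only. The
corresponding difference for $M_\alpha$ is $J_\fp$ minus its conditional
mean, where
$$J_\fp=\sum_{x:\ \fp\mid\alpha_x}c_\fp(\alpha_x)\,y'_xy_x^* .$$

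As $\Nm\fp>z$, the $x$ in this sum have distinct first coordinates and
distinct second coordinates. So the $y_x$ occurring are orthogonal, and
so are the $y'_x$. It follows that $\|J_\fp\|\le2H\rho$, and that the
conditional means of $J_\fp J_\fp^*$ and $J_\fp^*J_\fp$ have norm at most
$4H^2\rho/\Nm\fp$. The sum of $1/\Nm\fp$ over the primes involved is at
most $H^2$. Freedman's inequality gives
\begin{equation}\label{trace}
\EE\operatorname{tr}(M_\alpha M_\alpha^*)^{k/2}\ll
|B|^4(CkH^2\rho^{1/2})^k .
\end{equation}

In case (b) replace $\omega_i$ by $\min(\omega_i,L)$ and subtract the new
conditional mean. The same argument then applies. Each $\omega_i$ is a
sum of independent Bernoulli variables of total mean at most $1$. Hence
$\omega_i>L$ has probability at most $e^{-L}$, and
$\EE\Upsilon^{2k}\le H^k$. So the replacement changes $\Psi$ by
$O(H^2e^{-L/3k})$ in $L^k$, and \eqref{trace} remains valid.

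\emph{Passage to $G$.} By \eqref{size} we may ignore the $\alpha$ for
which some $\alpha_x$ leaves $P\mathcal D$. The trace in \eqref{trace} is
a combination of $|B|^{2k}$ products of $k$ values of $\Psi$, with
coefficients of modulus at most $1$. Each product expands into at most
$2^k$ terms. A term consists of a function of the residues modulo the
primes of norm at most $w$, at most $k$ values of $\Upsilon$, and the
condition that $\alpha$ avoids at most $k$ classes modulo each $\fp$ with
$w<\Nm\fp\le z_*$.

Bound this last condition from above and below by Bonferroni's
inequalities of order $s\approx L^{0.2}$. On random integers the two
bounds for the term differ by at most $H^{2k}(Ck\log L)^s/s!$. They
involve only classes modulo ideals of norm at most
$W^nz_*^{s+1}R_0^{8k}\le X^{1/2}$. Such a class has its expected density
in $P\mathcal D$ up to a factor $1+O(X^{-1/2n})$. So the mean of each
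product over the integers in $P\mathcal D$ differs from its mean over
random integers by $O(\exp(-L^{0.2}))$. Since
$|B|^{2k}\rho^{-k/4}\le\exp(L^{0.14})$, Markov's inequality proves
\eqref{claim}.

\emph{Conclusion.} Let $\psi'_u$ be $\psi_u$ restricted to the set where
$|\psi_u|\le\eps^{-1/4}$, and let $f'$ be the average of the
$T_u\psi'_u$. Then $\|f-f'\|_1\le|B|N^2\eps^{1/4}$ and $\|f-f'\|_2\le N$.
Splitting $\bar f$ gives
$$\EE\,\Psi(f-f')\bar f\ll HZ|B|N^2\eps^{1/4}+HN\zeta .$$
Next, replace $\alpha$ by $\alpha_x$ and average over $x\in B^2$. This gives
$$\EE\,\Psi\cdot T_u\psi'_u\cdot\overline{T_{u'}\psi_{u'}}\ll
\EE\,\|M_\alpha\|\,r(\alpha)r'(\alpha),$$
where $r(\alpha)$ and $r'(\alpha)$ are the root mean squares of
$\psi'_u(\alpha_x)$ and $\psi_{u'}(\alpha_x)$ over $x\in(B+B)^2$. By
\eqref{claim} and $r(\alpha)\le\eps^{-1/4}$, the right side is
$\ll N^2\rho^{1/4}+HN\eps^{1/4}$.
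\end{proof}

\begin{proof}[Proof of Proposition \ref{P4}]
We use the following test functions:
\begin{enumerate}
\item[(i)] $\phi=(1-\chi_0(S/\lambda))\tilde g$, with $\lambda$ as in the
  proposition;
\item[(ii)] $\phi=S\chi_0(S/\lambda)\tilde g$ or
  $\phi=S^2\chi_0(S/\lambda)^2\tilde g$, with $\lambda=\lambda_1$.
\end{enumerate}
The main point is the inequality
\begin{equation}\label{key}
|\la\tilde g,\phi\ra|^2\le C_2\fS\lambda^{-1/5}
\big(\|\phi\|_2^2+\lambda^2\fS\big),\qquad C_2\text{ absolute}.
\end{equation}

\emph{Step 1: $\phi$ is not concentrated.} We have $\phi=aA\psi$, where
\begin{align*}
\psi&=\lambda^{-2}a\chi(S/\lambda)S\tilde g,&
\chi(y)&=(1-\chi_0(y))/y^2&&\text{in case (i)},\\
\psi&=a\chi(S/\lambda)\tilde g,&
\chi(y)&=\chi_0(y)\text{ or }\lambda y\chi_0(y)^2&&\text{in case (ii)}.
\end{align*}
In all cases $\chi(S/\lambda)=\int\hat\chi(\tau)e^{i\tau S/\lambda}d\tau$
with $\hat\chi(\tau)\ll\exp(-c\sqrt{|\tau|})$. Put
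$\Delta=\lambda^{-1}\log w$. The operator $e^{i\tau S/\lambda}$ is unitary,
and its norm on $L^\infty$ is at most $e^{C|\tau|\Delta}$.

In case (ii) we have $\|\tilde g\|_\infty\ll L$. In case (i), Lemma
\ref{L1} gives $\|S\tilde g\|_4\ll(\log w)^2$, so the part of $S\tilde g$
exceeding $e^t(\log w)^2$ has $L^2$-norm $\ll e^{-t}(\log w)^2$. Cut the
integral at $|\tau|=t\ge1$ and put $N=\Delta^{1001}$. Then each of $\psi$,
$A\psi$, $\phi$ has $L^2$-norm at most $N$ and splits as $f_1+f_2$ with
\begin{equation}\label{split}
\|f_1\|_\infty\le Ne^{Ct\Delta},\qquad\|f_2\|_2\le Ne^{-c\sqrt t}.
\end{equation}

\emph{Step 2: the small primes.} Define $z_0$ by
$\log z_0=\lambda^{-1/10}\log w$, and let $z_0\le z\le z_*$. Then
$\Delta\le(\log z)^{10}$. Choose $\ell\asymp\log z$ so that $\sigma_\ell$
is supported in an admissible box $B$, and let $T$ be the even part of
$\sigma_\ell$. Then $A$ is an average of operators $T_u$, and we may take
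$\rho=\ell^{-r}$.

Apply Lemma \ref{L5}(a) to $f=A\psi$ with $p=a^2$, $k\approx(\log z)^{12}$
and $t=\log z$. Since $r\ge10^6$, we have $\eps\le e^{-k}$ and
$$\EE(\varpi_{z'}-\varpi_z)|\phi|^2\ll(\log z)^{-21}.$$
Summing over $z=z_0,z_0^2,z_0^4,\dots$ gives, for large $w$,
\begin{equation}\label{low}
\EE\,\varpi_{z_*}|\phi|^2\le2\lambda^{-1/10}\|\phi\|_2^2+\lambda^2\fS .
\end{equation}

\emph{Step 3: the large primes.} Put $\delta=\lambda^{1/10}/100$ and
$k=2\lceil100/\delta\rceil$. Let $\ell$ be a power of $2$ near a small
multiple of $L^{1/100}$. Let $\lambda_2>0$ be small in terms of $K,h,w$.
We define a function $J$ on $T_F$ and a threshold $\kappa$ as follows.
\begin{itemize}
\item In case (i) with $\lambda\ge\lambda_2$, put
  $J(\theta)=\|S_\cC(\theta)\|$ and $\kappa=\lambda/4$, where $\cC$ is
  given by $0\le\log u_v\le\ell$ for all $v\ne v_0$.
\item In case (i) with $\lambda<\lambda_2$, put $J=\sigma_\ell^\sharp$ and
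  $\kappa=\lambda/(2\|a\|_\infty^2)$.
\item In case (ii), put $J=\sigma_\ell^\sharp$ and $\kappa=L^{-3}$.
\end{itemize}
The Lipschitz constant of $J$ is $O_w(e^\ell)$ in the first situation and
$e^{O(\ell)}$ in the others. Let the side of $B$ be $L^7$ times this bound.
The set $\{J\ge\kappa/2\}$ has measure at most $\rho=|B|^{-\delta}$. In the
first situation this follows from Lemma \ref{L3} with $m=r$, because
$|B|=e^{(d+o(1))\ell}$. In the others it follows from Lemma \ref{L2}, the
choice of $\lambda_2$, and $r\ge10^6$.

Smoothing the indicator function of this set with the Fej\'er kernel gives
a real function $T$ on $B$ with
$$0\le\hat T\le1,\qquad\sum T(b)^2\le\rho,\qquad
\hat T\ge1-L^{-3}\ \text{ on }\{J\ge\kappa\}.$$
In Lemma \ref{L5}(b) we now have $\eps\le|B|^{-30}$. We use \eqref{split}
with $t=(\log L)^{10}$.

In case (i), every frequency $\xi$ of $\phi$ has
$\|S(\pr\xi)\|\ge\lambda/2$. So $J(u\pr\xi)\ge\kappa$ for one of $L^{O(1)}$
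units $u$. This follows from \eqref{conv}; in the first situation we also
use that $\cU-\cU*\cC$ has total variation $o(1)$. Partition the
frequencies accordingly and divide by $\hat T(u\pr\xi)$. This represents
$\phi$ exactly as an average of functions $T_u\psi_u$ with
$\|\psi_u\|_2\le L^{O(1)}$. As $Z\le|B|$, Lemma \ref{L5}(b) with $p=1$ gives
\begin{equation}\label{high}
\EE\,\varpi_{z_*}(\Upsilon/\bar\Upsilon-1)|\phi|^2=O(L^{-1}).
\end{equation}

In case (ii), replace $T$ by its convolution with the even part of
$\sigma_\ell$, and double the side of $B$. Then $A$ differs from an average
$A'$ of operators $T_u$ by $O(L^{-3})$ in norm. Put $\phi'=aA'\psi$, so that
$\|\phi-\phi'\|_2\ll_wL^{-2}$. The function $A'\psi$ inherits a splitting
from $\psi$ with $Z\le|B|^2$. Lemma \ref{L5}(b) with $p=a^2$ gives
\eqref{high} for $\phi'$. Both $|g|/\nu$ and $\varpi_{z_*}$ are $O(L)$. So
in integrals against these two weights we can pass between $\phi$ and
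$\phi'$ at the cost of a factor $2$ and an error $O(L^{-1})$.

\emph{Step 4: conclusion.} In both cases \eqref{maj}, \eqref{high} and
\eqref{low} show that $\EE(|g|/\nu)|\phi|^2$ is at most an absolute
constant times $\lambda^{-1/5}(\|\phi\|_2^2+\lambda^2\fS)$. The prime
number theorem gives $\EE|g|D\le(4+o(1))\fS$. Since
$|\tilde g|=|g|(D/\nu)^{1/2}$, Cauchy's inequality proves \eqref{key}.

In case (i) we have
$\|1_{|S|\ge\lambda}\tilde g\|_2^2\le\|\phi\|_2^2\le\la\tilde g,\phi\ra$,
and \eqref{key} gives the first claim.

Let $\phi_1,\phi_2$ be the two functions in (ii). Then
$\|\phi_1\|_2^2=\la\tilde g,\phi_2\ra$ and
$\|\phi_2\|_2\le\lambda_1\|\phi_1\|_2$. So \eqref{key} for $\phi_2$ gives
$\|\phi_1\|_2\ll\lambda_1^{0.45}$, and then \eqref{key} for $\phi_1$ gives
$\la\tilde g,\phi_1\ra\ll\lambda_1^{0.35}$.
\end{proof}

\section{Proof of Theorem \ref{T}}

Choose the absolute constant $\lambda_0$ so small that
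$\sum2C_0\lambda^{4/5}\le1/10$, where the sum is over the powers
$\lambda<\lambda_0$ of $2$. This fixes $m$ and $d_0$. By Proposition
\ref{P4} and the spectral theorem,
$$|\la\tilde g,S\,1_{|S|<\lambda_0}\tilde g\ra|\le\fS/10+o(1).$$

Let $\Pi$ be the projection onto the frequencies $\xi$ with
$\pr\xi\in\Theta$. It commutes with $A$ and with multiplication by $a$,
and its range contains that of $1_{|S|\ge\lambda_0}$. Hence Proposition
\ref{P3} gives
$$|\la\tilde g,S\,1_{|S|\ge\lambda_0}\tilde g\ra|
\le\lambda_0^{-1}\|\Pi S\tilde g\|_2^2
\le\lambda_0^{-1}\|a\|_\infty^2\|\Pi Ag\|_2^2\ll(\log w)^{3-r}+o(1).$$
For large $w$ we conclude that $|\la g,Ag\ra|\le\fS/5+o(1)$.

Write $\nu\Phi$ for the function $\nu(\alpha)\Phi(\alpha/P)$. By
\eqref{size} we have $A(\nu\Phi)=\Phi\,A\nu+o(1)$ uniformly. Since $A\nu$
has period $W$, the prime number theorem gives
$\la g,A(\nu\Phi)\ra=o(1)$. Also $\EE\,\nu(\alpha)\nu(\alpha\pm hu)=\fS$
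for every unit $u$, so $\la\nu\Phi,A(\nu\Phi)\ra\ge\fS/2-o(1)$. Therefore
$$\la\Lambda,A\Lambda\ra\ge\fS/2-\fS/5-o(1)>0$$
for all large good $P$.

So there are primes $\pi_1,\pi_2$ in the support of $\Lambda$ and a unit
$u$ with $\pi_2-\pi_1=hu$. This equation holds in $\OO_K$, and not only in
$G$, by \eqref{size} and the choice of $\Phi$. Then $\pi=\pi_1/u$ and
$\pi+h$ are both prime, and $\Nm\pi\asymp P^n$. There are infinitely many
good $P$, so the theorem is proved. \qed

\end{document}
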